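\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{rmq}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\jx}{\langle x/\lambda\rangle}
\newcommand{\tu}{\widetilde{u}}
\newcommand{\tv}{\widetilde{v}}
\newcommand{\tg}{\widetilde{g}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Finite time blow-up of the Euler-Korteweg system\\ for small rotational data}
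\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Audiard and Haspot proved that in dimension $d\geq 3$, small localized irrotational perturbations
of a stable constant state generate global solutions of the Euler-Korteweg system. In presence of
vorticity only lower bounds on the lifespan were known. We show that small solutions with vorticity
can blow up. For every $d\geq 3$, every capillarity and every stable pressure law, we construct
compactly supported velocities of size $\ve$ in $C^{1,\alpha}$ such that, starting from a constant
density, the solution is classical on $[0,1/\ve)$ and its vorticity becomes infinite at time
$1/\ve$. No vacuum appears: the density remains within $O(\ve)$ of a constant in $C^3$. If $d\geq 5$
the data are small in $H^s$ for some $s>d/2+1$, which is the class of the local well-posedness
theory. The proof combines a cascade of vortex rings, modified energy estimates, and an induction on
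scales which controls the acoustic waves up to the singular time.
\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
En dimension $d\geq 3$, pour toute capillarit\'e et toute loi de pression stable, on construit des
solutions du syst\`eme d'Euler-Korteweg dont le tourbillon explose en temps fini. La densit\'e
initiale est constante et la vitesse initiale est arbitrairement petite dans $C^{1,\alpha}$, ainsi
que dans $H^s$ pour un $s>d/2+1$ si $d\geq 5$. La densit\'e reste proche d'une constante jusqu'au
temps d'explosion.
\end{abstract}

\tableofcontents

\section{Introduction}
An inviscid capillary fluid of density $\rho$ and velocity $u$ obeys the Euler-Korteweg system
\begin{equation}\label{EK}
\left\{
\begin{array}{l}
\p_t\rho+\dv(\rho u)=0,\\[1mm]
\p_tu+u\cdot\n u+\n g(\rho)=\n\Big(K(\rho)\Delta\rho+\frac12K'(\rho)|\n\rho|^2\Big),\\[1mm]
(\rho,u)|_{t=0}=(\rho_0,u_0),\qquad x\in\R^d.
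\end{array}\right.
\end{equation}
The function $g$ is determined by the pressure law and $K>0$ is the capillarity. Both are assumed
smooth on an open interval $I\subset(0,\infty)$. The choice $K=\kappa/\rho$ gives quantum
hydrodynamics. The system couples a quasi-linear Schr\"odinger equation, which governs the density
and the potential part of the velocity, with a transport equation for the vorticity.

This article deals with the behaviour of solutions near a constant state $(\rho_c,0)$,
$\rho_c\in I$. Our results are theorems \ref{theo3} and \ref{theo5} in section \ref{results}. To put
them in context, we begin with the local theory of Benzoni-Gavage, Danchin and Descombes.

\begin{theo}[\cite{BDD}]\label{LWP}
Let $s>d/2+1$ and $(\rho_0-\rho_c,u_0)\in H^{s+1}\times H^s$, with $\rho_0$ valued in a compact
subset of $I$. Then \eqref{EK} has a unique maximal solution such that
$(\rho-\rho_c,u)\in C([0,T^*),H^{s+1}\times H^s)$.
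\end{theo}

\subparagraph{Blow-up criterion:} it is also proved in \cite{BDD} that if $T^*<\infty$, then either
$\rho$ leaves every compact subset of $I$, or $\|\rho(t)\|_{W^{2,\infty}}+\|\n u(t)\|_\infty$ is
unbounded on $[0,T^*)$. In particular $T^*$ does not depend on $s$, and $H^\infty$ data have
$H^\infty$ solutions.

\paragraph{Small solutions, with and without vorticity}
Assume $g'(\rho_c)>0$ and $d\geq 3$. Audiard and Haspot \cite{AH} proved that if the data are small,
smooth, localized and \emph{irrotational}, then the solution is global and scatters. Their proof
relies on dispersion, and the vorticity does not disperse. It is thus natural to ask whether
irrotationality is a limitation of the method or a true requirement.

The known results on this question are lower bounds for the lifespan. Audiard \cite{Aud} obtained a
bound that depends only on the solenoidal part of $u_0$, and Sun \cite{Sun} showed in dimension $3$
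that the lifespan is at least of the order of the inverse of its $H^s$ norm, $s>5/2$. See also
\cite{KTY}. In the other direction, \cite{Aud} contains an example of blow-up for quantum fluids.
It is due to the appearance of vacuum, so it takes place far from the constant state. Implosions
have been constructed in \cite{HG} for some viscous Korteweg systems. We know of no earlier example
of blow-up for \eqref{EK} in which the density stays in a compact subset of $I$, nor of any example
with small data near a stable state.

We prove that irrotationality is a true requirement, at least at finite regularity: whatever $K$
and $g$ are, there exist arbitrarily small data whose vorticity blows up in finite time.

\paragraph{Singularities of incompressible flows}
The singularity comes from vortex stretching. For the incompressible Euler equations, Elgindi
\cite{Elg} discovered that axisymmetric flows without swirl of class $C^{1,\alpha}$ can blow up when
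$\alpha$ is small, see also \cite{EGM}. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave a
different construction. They use infinitely many nested vortex rings, each one stretched by the
larger ones, and solve the equations backward from the singular time. The optimal range
$\alpha<1/3$ has since been reached by Shkoller \cite{Shk}, Chen, Shao-Wei-Zhang-Zhang (who treat
all dimensions $d\geq3$) and Bang-Cheskidov \cite{BC}; we refer to \cite{BC} for references.
Blow-up from smooth data was obtained by OpenAI with another mechanism, see \cite{Zhe,ABC,SWZ}.

\paragraph{From incompressible to capillary flows}
A small solution of \eqref{EK} has a small Mach number, so it follows an incompressible flow $v$ for
some time. This does not imply blow-up. The error estimates contain a factor
$\exp(C\int\|\n v\|_\infty dt)$, which is infinite at the singular time, whereas the acoustic waves
emitted by the large scales have a fixed size. These waves travel at unbounded speed, so the
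singular region cannot be isolated from them. They also modify the coefficients of the third order
terms.

Our starting point is that capillarity makes the fluid stiffer at small scales. Waves of length
$\lambda\ll1$ have speed $1/\lambda$, hence a vortex of size $\lambda$ and vorticity $\ve$ has Mach
number $\ve\lambda^2$. We group the rings in \emph{generations}, of sizes
$\lambda_n=\lambda_{n-1}^Q$ with $Q$ large, and we construct a sequence of exact smooth solutions of
\eqref{EK} by adding one generation at a time. The $n$-th generation is designed as an
incompressible flow in the strain created at the origin by the previous exact solution, acoustic
waves included. Thus the old waves are never treated as errors. The new error is of relative size
$\lambda_n^2$, and it is amplified by at most $\lambda_{n-1}^{-C}$ with $C$ independent of $Q$.
Since the gain is a power of $\lambda_n$, a stability estimate in the energy space and a tame
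estimate in a high Sobolev space are enough to close the induction.

Several ingredients come from earlier work. The cascade of section \ref{seccascade} is a variant of
the one in \cite{CMZ}. We prove it in full because we need an exterior strain, all dimensions, and
Sobolev bounds that are uniform in the number of rings. Building a singularity through a sequence of
exact solutions at widely separated scales is the pattern of \cite{Zhe,ABC,SWZ}. The gauge functions
of section \ref{secenergy} go back to \cite{BDD}, and the cancellation of the linear pressure term
to \cite{AH,Aud}. The stability estimate is of the same type as the relative energy estimates of
\cite{GLT}.

\paragraph{Plan of the article}
Section \ref{results} contains the statements and the notations. In section \ref{secenergy} we
derive the two energy estimates from a single linear lemma. Section \ref{seccascade} is purely
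incompressible and constructs one generation of rings. In section \ref{secinduction} we insert the
generations one after the other in \eqref{EK}, and in section \ref{seclimit} we pass to the limit.
Some standard potential estimates are gathered in the appendix.

\section{Main results, tools and notations}\label{results}
\paragraph{The results} We work under the stability condition of \cite{AH}.
\begin{assumption}\label{stab}
The functions $K$ and $g$ are smooth on $I$, $K>0$, and $\rho_c\in I$ satisfies $g'(\rho_c)>0$.
\end{assumption}
\noindent Let $\QQ=\n\Delta^{-1}\dv$ and $\PP=\mathrm{Id}-\QQ$, and set once and for all
$$s_0=\frac{d+5}{2}.$$
We say that a solution of \eqref{EK} on a time interval $\mathcal{J}$ is \emph{regular} if $\rho$ is
valued in $I$ and
\begin{equation}\label{class}
\rho-\rho_c\in C(\mathcal{J},H^{s_0+1}),\qquad \QQ u\in C(\mathcal{J},H^{s_0}),\qquad
u\in C(\mathcal{J},H^2\cap C^1_b).
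\end{equation}
Since $H^{s_0+1}\subset C^3_b$, a regular solution is classical: every term of \eqref{EK} is a
continuous function.

\begin{theo}\label{theo3}
Let $d\geq3$. Under assumption \ref{stab}, there exist $\alpha\in(0,1)$ and $C\geq1$ with the
following property. For any $\ve\in(0,1]$ there is a divergence free vector field $u_0$, supported
in the unit ball and smooth outside the origin, such that
$$\|u_0\|_{C^{1,\alpha}}+\|u_0\|_{H^2}\leq C\ve,$$
and such that \eqref{EK} with data $(\rho_c,u_0)$ has a unique regular solution on $[0,T)$,
$T=1/\ve$. Its velocity belongs to $C([0,T),C^{1,\alpha})$, and for all $t\in[0,T)$ we have
$\|\rho(t)-\rho_c\|_\infty\leq\rho_c/2$,
\begin{equation}\label{small}
\|\rho(t)-\rho_c\|_{H^{s_0+1}}+\|\QQ u(t)\|_{H^{s_0}}+\|u(t)\|_{H^2\cap L^\infty}\leq C\ve,
\end{equation}
\begin{equation}\label{rate}
\frac{1}{C(T-t)}\leq\|\curl u(t)\|_\infty\leq\frac{C}{T-t}.
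\end{equation}
\end{theo}

\begin{theo}\label{theo5}
Let $d\geq5$. In theorem \ref{theo3} one can require in addition that, for $s=d/2+1+\alpha$,
$$\|u_0\|_{H^s}\leq C\ve,\qquad (\rho-\rho_c,u)\in C([0,T),H^{s+1}\times H^s).$$
In particular there are compactly supported data, arbitrarily small in $H^{s+1}\times H^s$, for which
the maximal time of theorem \ref{LWP} is finite.
\end{theo}

\begin{rmq}
The quantities $\rho_0-\rho_c$ and $\QQ u_0$ vanish, so they satisfy the smallness and localization
hypotheses of \cite{AH} in any norm. The blow-up is entirely due to $\PP u_0$, and it occurs on the
time scale of the lower bound of \cite{Sun}. By \eqref{small}, $\Delta\rho$ and $\dv u$ remain
bounded up to time $T$. These two quantities control the continuation of irrotational solutions (see
\cite{BDD,AH}), but they do not control rotational ones.
\end{rmq}

\begin{rmq}
We do not prove blow-up from $C^\infty$ data. The exponent $\alpha$ is small, and our velocities are
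much less regular than those of \cite{AH}. For $d=3,4$ we do not reach the class of theorem
\ref{LWP} either, which is why existence and uniqueness are proved directly in the class
\eqref{class}. For $d=3$ this reflects a known obstruction: our flows are axisymmetric without
swirl, and incompressible flows of this kind are global in $H^s$, $s>5/2$ (see \cite{Dan}).
\end{rmq}

\paragraph{Some tools and notations}
\subparagraph{Functional spaces}
The $L^p$ norm is $\|\cdot\|_p$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
$$\|(l,u)\|_{X^s}=\|l\|_{H^{s+1}}+\|u\|_{H^s}.$$
We set $2_*=2d/(d+2)$. By Sobolev's embedding,
\begin{equation}\label{prod}
\Big|\int fh\,dx\Big|\lesssim\|f\|_{2_*}\|h\|_{H^1},\qquad
\|fh\|_{H^1}\lesssim(\|f\|_\infty+\|\n f\|_d)\|h\|_{H^1}.
\end{equation}
We use Moser's inequality (see \cite{MB})
\begin{equation}\label{moser}
\|\p^\beta f\,\p^\gamma h\|_2\lesssim\|f\|_\infty\|\n^kh\|_2+\|\n^kf\|_2\|h\|_\infty,\qquad
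|\beta|+|\gamma|=k,
\end{equation}
and the composition rules (see \cite{BCD}): if $F$ is smooth, $F(0)=0$ and $\|f\|_\infty$ is
bounded, then $\|F(f)\|_{H^s}\lesssim\|f\|_{H^s}$. If also $F'(0)=0$, then
$\|F(f)\|_{H^s}\lesssim\|f\|_\infty\|f\|_{H^s}$.

\subparagraph{Vorticity}
We write $(\n u)_{ik}=\p_ku_i$ and $\curl u=\n u-(\n u)^T$, so that
\begin{equation}\label{lamb}
u\cdot\n u=(\curl u)u+\n|u|^2/2.
\end{equation}
For a matrix field, $(\dv\om)_i=\sum_k\p_k\om_{ik}$. A divergence free field is recovered from its
vorticity by the Biot-Savart law $v=\dv\Delta^{-1}\curl v$.

\subparagraph{Symmetry}
Let $x=(x',z)\in\R^{d-1}\times\R$ and $r=|x'|$. A scalar function is called \emph{symmetric} if it
is invariant under $O(d-1)\times O(1)$, and a vector field if it is equivariant. By uniqueness,
\eqref{EK} preserves this symmetry. A symmetric field reads $u=u^re_r+u^ze_z$, where $u^r$ vanishes
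on the axis and $u^z$ on the plane $z=0$. It is odd in $x$, and $\n u(0)$ is diagonal. The only non
zero entries of $\om=\curl u$ are
$$\om_{id}=-\om_{di}=\zeta\,x_i/r\quad(i<d),\qquad\text{where }\zeta=\p_zu^r-\p_ru^z.$$
The matrix $\om$ is even in $x$ and odd in $z$. If it is compactly supported, its moments of order
$0$ and $1$ therefore vanish.

\section{Reformulation of the equations and energy estimates}\label{secenergy}
As in \cite{BDD}, we use the unknown $l=\int_{\rho_c}^\rho\sqrt{K(s)/s}\,ds$, and we consider
$a=\sqrt{\rho K(\rho)}$ and $\tg=g(\rho)-g(\rho_c)$ as functions of $l$. With $w=\n l$ and
$D_t=\p_t+u\cdot\n$, the system becomes
\begin{equation}\label{EKl}
\left\{
\begin{array}{l}
D_tl+a(l)\dv u=0,\\[1mm]
D_tu+\n\tg(l)=\n\big(a(l)\Delta l+\frac12|w|^2\big).
\end{array}\right.
\end{equation}
We set $c^2=\tg'(0)>0$, $m=8s_0=4d+20$, and
$$\mathcal{N}(l,u)=\|l\|_{W^{2,\infty}}+\|\n u\|_\infty.$$
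In this section all densities satisfy
\begin{equation}\label{delta0}
\|l(t)\|_{W^{1,\infty}}\leq\delta_0,
\end{equation}
where $\delta_0\leq1$ is a small constant depending only on $d,K,g,\rho_c$. We choose it so that in
particular $|\rho-\rho_c|\leq\rho_c/2$ and $\rho$ stays in a compact subset of $I$. Since we shall
work on times of order $1/\ve$, no constant may depend on the length of the time interval.

Both estimates below are consequences of the following linear lemma.

\begin{lemma}\label{linear}
Let $(l,u)$ be a regular solution on $[0,T]$ satisfying \eqref{delta0}, and $\nu\in\{0,m\}$. Let
$(h,U)\in C([0,T],X^2)\cap C^1([0,T],X^0)$ solve
\begin{equation}\label{lin}
\left\{
\begin{array}{l}
D_th+a\dv U+w\cdot U+\nu a'\,w\cdot\QQ U=f_1,\\[1mm]
D_tU+c^2\n h-\n\big(a\Delta h+(1+\nu a')\,w\cdot\n h\big)=f_2+\n p,
\end{array}\right.
\end{equation}
where $p\in C([0,T],H^1)\cap C^1([0,T],L^{2_*})$. Set $Z=\|(h,U)\|_{X^0}$ and
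$P=\sup_{[0,T]}\|p\|_{2_*}$. Then
$$Z(t)\lesssim Z(0)+P+\int_0^t\Big(\|\n u\|_\infty(Z+P)+\|(f_1,f_2)\|_{X^0}
+\|D_tp\|_{2_*}\Big)ds.$$
\end{lemma}

\begin{proof}
Define two gauge functions of $l$ by
$$a\va'=(1+\nu a')\va,\quad\va(0)=1,\qquad a\psi'=\va,\quad\psi(0)=0,$$
and set $Y=\va\,\QQ U+\psi\,\PP U$ and $\Pi=\frac a\va\dv(\va\n h)$. Then \eqref{lin} is exactly
$$D_th+\frac a\va\dv Y=f_1,\qquad D_tU=\n(\Pi-c^2h+p)+f_2.$$
We consider the energy
$$\mathcal{E}=\frac12\int\Big(\va|\QQ U|^2+2\psi\,\QQ U\cdot\PP U+|\PP U|^2+\va|\n h|^2
+\frac\va a(c^2h^2-2ph)\Big)dx+C_0P^2.$$
If $\delta_0$ is small and $C_0$ is large, \eqref{prod} gives $\mathcal{E}\sim Z^2+P^2$.

We differentiate $\mathcal E$ with the formula $\frac d{dt}\int f=\int(D_tf+f\dv u)$. Since
$D_tl=-a\dv u$, the terms where $D_t$ falls on a coefficient are $O(\|\n u\|_\infty\mathcal{E})$,
and so are those that contain the factor $\dv u$. The same holds for the contributions of the
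commutators $[D_t,\n]h=-(\n u)^T\n h$ and $[D_t,\QQ]U=-[D_t,\PP]U$, because
\begin{align*}
[D_t,\QQ]U&=\PP(u\cdot\n\QQ U)-\QQ(u\cdot\n\PP U)\\
&=-\PP\big((\n u)^T\QQ U\big)-\QQ\big(\PP U\cdot\n u-(\dv u)\PP U\big).
\end{align*}
The terms containing $f_1$, $f_2$ or $D_tp$ are bounded by
$C\mathcal{E}^{1/2}(\|(f_1,f_2)\|_{X^0}+\|D_tp\|_{2_*})$. What remains is
$$\int Y\cdot\n(\Pi-c^2h+p)-\int\va\n h\cdot\n\Big(\frac a\va\dv Y\Big)-\int(c^2h-p)\dv Y.$$
The second term equals $\int\Pi\dv Y$, so that the sum is zero. Therefore
$$\frac{d}{dt}\mathcal{E}\lesssim\|\n u\|_\infty\mathcal{E}
+\big(\|(f_1,f_2)\|_{X^0}+\|D_tp\|_{2_*}\big)\mathcal{E}^{1/2},$$
and the lemma follows.
\end{proof}

\begin{prop}[Tame estimate]\label{tame}
Any $H^\infty$ solution of \eqref{EKl} satisfying \eqref{delta0} verifies
$$\|(l,u)(t)\|_{X^m}\leq C\|(l,u)(0)\|_{X^m}\exp\Big(C\int_0^t\mathcal{N}(l,u)ds\Big).$$
\end{prop}

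\begin{proof}
The integer $m$ is even. Let $(h,U)=\Delta^{m/2}(l,u)$. In the Leibniz formula
$$\Delta^{m/2}(f\tilde f)=f\Delta^{m/2}\tilde f+m\n f\cdot\n\Delta^{m/2-1}\tilde f+\cdots,$$
the omitted terms carry at least two derivatives on $f$. As $\n\Delta^{m/2-1}\dv u=\QQ U$, applying
$\Delta^{m/2}$ to \eqref{EKl} gives \eqref{lin} with $\nu=m$ and $p=0$. The remainders are as
follows, where $F_1,F_2$ stand for components of $\n u$, $\n^2l$ or $\n^2(a(l))$:
\begin{itemize}
\item $f_1$ is a sum of products $\p^\beta F_1\,\p^\gamma F_2$ with $|\beta|+|\gamma|=m-2$,
\item $f_2$ is a sum of such products with $|\beta|+|\gamma|=m-1$, and of
$-\n\Delta^{m/2}(\tg(l)-c^2l)$.
\end{itemize}
From \eqref{moser} and the composition rules,
$\|(f_1,f_2)\|_{X^0}\lesssim\mathcal{N}(l,u)\|(l,u)\|_{X^m}$. The low frequencies are controlled by
the conserved energy
$$\int\Big(\frac\rho2|u|^2+\frac K2|\n\rho|^2+\int_{\rho_c}^\rho\big(g(s)-g(\rho_c)\big)ds\Big)dx
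\sim\|(l,u)\|_{X^0}^2.$$
Since $\|(l,u)\|_{X^m}\sim\|(l,u)\|_{X^0}+\|(h,U)\|_{X^0}$, we conclude with lemma \ref{linear} and
Gronwall's lemma.
\end{proof}

\begin{prop}[Stability estimate]\label{stability}
Let $(l,u)$ be a regular solution on $[0,T]$. Let $(\bar l,\tu)$ have the regularity \eqref{class}
and solve, with $\bar a=a(\bar l)$ and $p$ as in lemma \ref{linear},
\begin{equation}\label{approx}
\left\{
\begin{array}{l}
\p_t\bar l+\tu\cdot\n\bar l+\bar a\dv\tu=0,\\[1mm]
\p_t\tu+\tu\cdot\n\tu+\n\tg(\bar l)-\n\big(\bar a\Delta\bar l+\frac12|\n\bar l|^2\big)=F-\n p,
\end{array}\right.
\end{equation}
where $F\in C([0,T],L^2)$. Assume that $l$ and $\bar l$ satisfy \eqref{delta0}, and set
$$\mathcal{M}=\mathcal{N}(l,u)+\mathcal{N}(\bar l,\tu)+\|\n\Delta\bar l\|_d+\|\n\dv\tu\|_d.$$
Then $Z=\|(l-\bar l,u-\tu)\|_{X^0}$ satisfies
$$\sup_{[0,T]}Z\leq Ce^{C\int_0^T\mathcal{M}}\Big(Z(0)+\sup_{[0,T]}\|p\|_{2_*}
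+\int_0^T\big(\|F\|_2+\|D_tp\|_{2_*}\big)dt\Big).$$
\end{prop}

\begin{proof}
The difference $(h,U)=(l-\bar l,u-\tu)$ solves \eqref{lin} with $\nu=0$ and
\begin{align*}
f_1&=U\cdot\n h-(a-\bar a)\dv\tu,\\
f_2&=-F-U\cdot\n\tu-\n\big(\tg(l)-\tg(\bar l)-c^2h\big)
+\n\Big((a-\bar a)\Delta\bar l-\frac12|\n h|^2\Big).
\end{align*}
We have $\|U\cdot\n h\|_{H^1}\lesssim\|U\|_2\|h\|_{W^{2,\infty}}+\|\n U\|_\infty\|\n h\|_2$ and
$\|\n|\n h|^2\|_2\lesssim\|\n^2h\|_\infty\|\n h\|_2$. Taylor's formula gives
$$\|a-\bar a\|_{H^1}\lesssim\|h\|_{H^1},\qquad
\|\tg(l)-\tg(\bar l)-c^2h\|_{H^1}\lesssim(\|l\|_{W^{1,\infty}}+\|\bar l\|_{W^{1,\infty}})\|h\|_{H^1}.$$
The two products involving $a-\bar a$ are estimated by \eqref{prod}. Hence
$\|(f_1,f_2)\|_{X^0}\lesssim\mathcal{M}Z+\|F\|_2$, and we apply lemma \ref{linear} and Gronwall's
lemma.
\end{proof}

\section{A cascade of vortex rings in a linear strain}\label{seccascade}
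In this section time runs backward from the singularity, and is denoted by $\tau\in[0,1]$. The
constants depend only on $d$ and on the number of derivatives involved.

Let $M(\tau)$ be a smooth family of matrices such that the field $M(\tau)x$ is symmetric. We study
symmetric solutions of
\begin{equation}\label{model}
\p_\tau V+\PP\big((\curl V)B\big)=0,\qquad\dv V=0,\qquad B=M(\tau)x+V.
\end{equation}
Equivalently, $\om=\curl V$ is transported by $B$ as a two-form:
\begin{equation}\label{transport}
\p_\tau\om+B\cdot\n\om+\om\n B+(\n B)^T\om=0.
\end{equation}
For $\om(0)\in C_c^\infty$ there is a unique local smooth solution, with compactly supported
vorticity, and it can be continued as long as $\int\|\n V\|_\infty d\tau$ is finite. For $M=0$ this
is the classical theory of the Euler equations \cite{MB}. The proof is the same for general $M$,
since the gradient of the additional drift is constant in space. In terms of $\zeta$, equation
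\eqref{transport} says that the measure $\zeta\,drdz$ is carried by the flow of $B$, or equivalently
\begin{equation}\label{zeta}
(\p_\tau+B\cdot\n)\frac{\zeta}{r^{d-2}}=-(\tr M)\frac{\zeta}{r^{d-2}}.
\end{equation}
If $\zeta$ vanishes near the origin, differentiating the Biot-Savart law gives
\begin{equation}\label{strain}
\n V(0)=S\,D,\qquad D=\diag(-1,\dots,-1,d-1),\qquad S=\int_{r,z>0}\mathcal K\,\zeta\,drdz,
\end{equation}
where $\mathcal K(r,z)=c_d\,r^{d-1}z\,(r^2+z^2)^{-(d+2)/2}$ and $c_d>0$. Note that $\mathcal K$ is
homogeneous of degree $-2$.

\subsection{The profile and the accumulated strain}
The flow of the field $Dx$ acts on the quadrant $\{r,z>0\}$ by $T_A(r,z)=(e^{-A}r,e^{(d-1)A}z)$. We
want a ring whose strain remains comparable to its maximum during a long part of this flow. Fix a
non zero $\zeta_\flat\in C_c^\infty((1,2)^2)$, $\zeta_\flat\geq0$. The function
$G_\flat(A)=\int \mathcal K(T_Ay)\zeta_\flat(y)dy$ is positive, and it decays exponentially as
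$A\to\pm\infty$. Set
$$G_1=\int_\R G_\flat,\qquad G_0=\min\Big(\int_0^1G_\flat,\int_{-1}^0G_\flat\Big),\qquad
A_*=\max\Big(2G_1,\frac{16G_1}{G_0}\Big).$$
We define the measure $\zeta_*\,dy$ as the integral over $b\in[0,A_*]$ of the images of
$\zeta_\flat\,dy$ by $T_{-b}$. Then $\zeta_*$ is smooth, nonnegative, and supported in a square
$[C_*^{-1},C_*]^2$. Moreover
$$G(A):=\int \mathcal K(T_Ay)\zeta_*(y)dy=\int_{A-A_*}^AG_\flat$$
satisfies
\begin{equation}\label{G}
0<G\leq G_1\ \text{ on }\R,\qquad G\geq G_0\ \text{ on }[0,A_*].
\end{equation}
We extend $\zeta_*$ as an odd function of $z$, and we fix
$$C_1=4C_*,\qquad L=4C_1^2e^{d-1}.$$
For a parameter $\eta\in(0,1]$ and $j\geq1$, let
$$N_j=(1+\eta)^{j-1},\qquad\mu_j(\tau)=\frac{\eta N_j}{(1+N_j\tau)^2},\qquad\text{so that}\quad
\int_0^1\mu_j\leq\eta.$$
The $j$-th ring will have amplitude $\eta N_j$ and will create a strain $S_j(\tau)D$ at the origin.
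The strain accumulated from the larger rings is
$$A_j(\tau)=\sum_{i<j}\int_0^\tau S_i,$$
and we expect that
\begin{equation}\tag{$\mathcal{S}_j$}
\frac12\,\eta N_j\,G(A_j)\leq S_j\leq2\,\eta N_j\,G(A_j).
\end{equation}

\begin{lemma}\label{ode}
If $(\mathcal{S}_i)$ holds on $[0,\tau^*]\subset[0,1]$ for all $i<j$, then on this interval
$$0\leq A_j\leq2G_1N_j\tau,\qquad\eta N_je^{-A_j/2}\leq C\mu_j,$$
with $C$ independent of $\eta$ and $j$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{G} and $\sum_{i<j}\eta N_i=N_j-1$. It also holds for the indices
$i<j$. Let $b_*=A_*/(2G_1)\geq1$. For times smaller than $b_*/N_i$ we have $A_i\leq A_*$, hence
$S_i\geq G_0\eta N_i/2$. Therefore, if $N_i\geq b_*/\tau$,
$$\int_0^\tau S_i\geq\frac{G_0b_*}{2}\,\eta\geq4\eta.$$
As $b_*/\tau\geq1$, the number of such indices $i<j$ is at least
$\log(N_j\tau/b_*)/\log(1+\eta)-1$. It follows that
$A_j\geq\max\big(0,4\log(N_j\tau/b_*)-4\big)$, which is the second bound.
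\end{proof}

\subsection{One generation of rings}
Let $0\leq J<J'$ be integers, $\lambda>0$, and $\ell_j=\lambda L^{-j}$. Suppose that
$S_1,\dots,S_J$ are given smooth functions on $[0,1]$, and that
\begin{equation}\label{hypM}
\begin{gathered}
(\mathcal{S}_j)\text{ holds and }\int_0^1S_j\leq1\ \text{ for }j\leq J,\\
M=\Big(\sum_{j\leq J}S_j\Big)D+E,\qquad|E(\tau)|\leq\eta.
\end{gathered}
\end{equation}
We solve \eqref{model} with initial vorticity $\sum_{J<j\leq J'}\zeta_j(0)$, where
$$\zeta_j(0,r,z)=\eta N_j\,\zeta_*(r/\ell_j,z/\ell_j).$$
Let $\om_j$ be the solution of the linear equation \eqref{transport} with data $\zeta_j(0)$, and
$V_j=\dv\Delta^{-1}\om_j$. Then $V=\sum V_j$. For $J<j\leq J'$ we define $S_j$ by
$\n V_j(\tau,0)=S_j(\tau)D$, and we set
$$z_j(\tau)=\ell_je^{(d-1)A_j(\tau)},\qquad
\Sigma_j(\tau)=\big\{|z|\geq z_j/C_1,\ |x|\leq C_1z_j\big\}.$$

\begin{prop}\label{cascade}
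There exists $\eta\in(0,1]$, depending only on $d$, such that under \eqref{hypM} the solution exists
on $[0,1]$ and satisfies, for $J<j\leq J'$:
\begin{enumerate}
\item[(a)] $(\mathcal{S}_j)$ holds, $\|\n V_j\|_\infty\leq C\mu_j$, and
$\int_0^1S_j\leq\int_0^1\|\n V_j\|_\infty\leq1$. In particular $A_j\leq j$.
\item[(b)] $\om_j$ is supported in $\Sigma_j$, and $\|\om_j\|_\infty\sim\eta N_je^{-(d-2)A_j}$.
\item[(c)] For all real $\sigma\geq0$ and all integers $i\geq0$,
$$\|\om_j\|_{\dot H^\sigma}\leq C_\sigma\,\eta N_j\,\ell_j^{d/2-\sigma}e^{(\sigma-d+2)A_j},\qquad
\|\n^{i+1}V_j\|_\infty\leq C_i\,\eta N_j\,\ell_j^{-i}e^{(i+1)A_j}.$$
\end{enumerate}
The constants do not depend on $J,J',\lambda$ or $M$.
\end{prop}

\begin{proof}
Let $\kappa=\log2/(2d+2)$. We assume that on $[0,\tau^*]$, for all $J<j\leq J'$ and all trajectories
of $B$ issued from the support of $\om_j(0)$,
\begin{equation}\label{boot}
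\Big|\log\frac{r(\tau)}{r(0)}+A_j\Big|\leq\kappa,\qquad
\Big|\log\frac{z(\tau)}{z(0)}-(d-1)A_j\Big|\leq\kappa,\qquad
\int_0^\tau\|\n V_j\|_\infty\leq1.
\end{equation}
We shall prove (a), (b), (c) on $[0,\tau^*]$, and show that the three quantities in \eqref{boot} are
in fact bounded by $C\eta$. For $\eta$ small, the proposition then follows by continuity.

\medskip\noindent\textbf{Position and strength of the rings.}
If $r$ and $z$ are multiplied by numbers in $[e^{-\kappa},e^\kappa]$, then $\mathcal K(r,z)$ is
multiplied by a number in $[1/2,2]$. Since $\zeta_j\,drdz$ is carried by the flow, \eqref{strain}
and \eqref{boot} imply $(\mathcal{S}_j)$ for all $j\leq J'$, and lemma \ref{ode} applies. Point (b)
follows from \eqref{boot}, \eqref{zeta} and $\tr M=\tr E$. In particular
$\|\om_j\|_\infty\leq C\mu_j$. Finally $0\leq A_{j+1}-A_j\leq1$, so by the choice of $L$
\begin{equation}\label{nested}
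z_{j+1}\leq\frac{z_j}{4C_1^2}.
\end{equation}

\medskip\noindent\textbf{Interaction between the rings.}
We write $B=A_j'Dx+V_j+e_j$, where
$$e_j=Ex+\sum_{J<k<j}(V_k-S_kDx)+\sum_{j<k\leq J'}V_k.$$
If $k<j$, the ring $\om_k$ lies in $\{z_k/C_1\leq|x|\leq C_1z_k\}$. Hence
$|\n^iV_k|\lesssim\mu_kz_k^{1-i}$ on the ball $\{|x|\leq z_k/(2C_1)\}$, which contains $\Sigma_j$ by
\eqref{nested}. Taylor's formula at the origin gives, for all $i\geq0$,
$$|\n^i(V_k-S_kDx)|\lesssim\mu_k\,\frac{z_j}{z_k}\,z_j^{1-i}\quad\text{on }\Sigma_j.$$
If $k>j$, the ring $\om_k$ lies in a ball of radius $C_1z_k\leq z_j/(4C_1)$, so that
$|\n^iV_k|\lesssim\mu_k(z_k/z_j)^dz_j^{1-i}$ on $\Sigma_j$. Altogether
\begin{equation}\label{ej}
|\n^ie_j|\leq C_i\,\theta_jz_j^{1-i}\ \text{ on }\Sigma_j,\qquad
\theta_j:=\eta+\sum_{k\neq j}2^{-|k-j|}\mu_k,\qquad\int_0^1\theta_j\leq3\eta.
\end{equation}

\medskip\noindent\textbf{Sobolev bounds.}
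We apply $\p^\gamma$, $|\gamma|=k$, to the equation \eqref{transport} for $\om_j$, and take the
scalar product with $\p^\gamma\om_j$. The linear field $A_j'Dx$ is treated exactly. Indeed
$A_j'\geq0$, $\tr D=0$, and
$$\om_jD+D\om_j=(d-2)\om_j,\qquad
[\p^\gamma,Dx\cdot\n]=\Big(\sum_iD_{ii}\gamma_i\Big)\p^\gamma,\qquad\sum_iD_{ii}\gamma_i\geq-k.$$
For the terms containing $V_j$ we use \eqref{moser} and $\|\n^{k+1}V_j\|_2\lesssim\|\n^k\om_j\|_2$.
For those containing $e_j$ we use \eqref{ej} and Poincar\'e's inequality
$\|\n^{k-i}\om_j\|_2\lesssim z_j^i\|\n^k\om_j\|_2$. We obtain
$$\frac d{d\tau}\|\n^k\om_j\|_2\leq\Big((k-d+2)A_j'+C_k\big(\|\n V_j\|_\infty+\theta_j\big)\Big)
\|\n^k\om_j\|_2.$$
By \eqref{boot} and \eqref{ej}, this gives the first bound of (c) for integer $\sigma$, and the
general case follows by interpolation. The second bound of (c) is a consequence of the first one and
of $\|f\|_\infty^2\lesssim\|f\|_2\|\n^df\|_2$.

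\medskip\noindent\textbf{Closing the bootstrap.}
From (b) and (c), $z_j\|\n\om_j\|_\infty\lesssim e^{(2d-1)A_j}\|\om_j\|_\infty$. The logarithmic
estimate \eqref{log} and lemma \ref{ode} imply
$$\|\n V_j\|_\infty\lesssim\eta N_j(1+A_j)e^{-(d-2)A_j}\lesssim\eta N_je^{-A_j/2}\lesssim\mu_j,$$
hence $\int_0^\tau\|\n V_j\|_\infty\leq C\eta$. Next, $V_j^r$ and $e_j^r$ vanish on the axis, and the
horizontal segment that joins a point of $\Sigma_j$ to the axis is contained in $\Sigma_j$. Moreover
$V_j^z$ vanishes for $z=0$, and $|z|\gtrsim z_j$ on $\Sigma_j$. Thus on $\Sigma_j$
$$\Big|\frac{B^r}{r}+A_j'\Big|+\Big|\frac{B^z}{z}-(d-1)A_j'\Big|\lesssim\mu_j+\theta_j.$$
Integrating along the trajectories, we bound the first two quantities in \eqref{boot} by $C\eta$.
\end{proof}

\section{The induction on scales}\label{secinduction}
From now on $\eta$ is fixed by proposition \ref{cascade}. Let $\ve\in(0,1]$, $T=1/\ve$, and
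$$\tau=1-\ve t=\ve(T-t).$$
For a large integer $Q$, we set
$$J_0=0,\qquad J_n=Q^n\ \ (n\geq1),\qquad\lambda_n=L^{-Q^{n+1}}\ \ (n\geq0).$$
Thus $\lambda_n=\lambda_{n-1}^Q$ and $L^{J_n}=1/\lambda_{n-1}$ for $n\geq1$. The $n$-th generation
consists of the rings $J_{n-1}<j\leq J_n$, with sizes $\ell_j=\lambda_nL^{-j}$. Let $\vartheta$ be a
smooth radial function, equal to $1$ for $|x|\leq1/2$ and supported in the unit ball.

\begin{prop}\label{induction}
If $Q$ is large enough, depending only on $d,K,g,\rho_c$, there is a sequence $(l^n,u^n)_{n\geq0}$
of symmetric $H^\infty$ solutions of \eqref{EKl} on $[0,T]$, with $(l^0,u^0)=0$, such that for all
$n\geq1$:
\begin{enumerate}
\item The matrix $M(\tau)=-\ve^{-1}\n u^{n-1}(t,0)$ satisfies \eqref{hypM} with $J=J_{n-1}$, the
$S_j$ being the strains of the previous generations. We denote by $V^n$ the solution given by
proposition \ref{cascade} for $(J,J',\lambda)=(J_{n-1},J_n,\lambda_n)$, and we set
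$v^n(t)=-\ve V^n(\tau)$.
\item $l^n(0)=0$ and $u^n(0)=u^{n-1}(0)+\dv\big(\vartheta\,\Delta^{-1}\curl v^n(0)\big)$.
\item With $\xi^n=u^n-u^{n-1}-v^n$, we have on $[0,T]$
\begin{equation}\label{Hn}
\|(l^n-l^{n-1},\xi^n)\|_{X^{s_0}}\leq\ve\lambda_n^{1/8},\qquad
\|(l^n,u^n)\|_{X^m}\leq\ve\lambda_n^{-m}.
\end{equation}
\end{enumerate}
\end{prop}

The rest of this section is the proof. We assume the result up to rank $n-1$, and we write
$(\bar l,\bar u)=(l^{n-1},u^{n-1})$, $\bar\rho$ for the corresponding density, and
$\lambda=\lambda_n$. In this section \emph{no constant depends on $n$, $Q$ or $\ve$}. We use the
notation
$$f\prec h\quad\Longleftrightarrow\quad|f|\leq\lambda_{n-1}^{-C}\,h=\lambda^{-C/Q}\,h
\ \text{ for some constant }C.$$
Observe that $e^{CJ_n}\prec1$. Observe also that if $f\prec\lambda^bh$ with $b>0$ fixed, then
$|f|\leq\lambda^{3b/4}h$ when $Q$ is large.

\subsection{The new generation}
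We have $\bar u=\sum_{k<n}(v^k+\xi^k)$, and the $v^k$ are divergence free. From \eqref{Hn},
\begin{equation}\label{old}
\|\bar l\|_{H^{s_0+1}}+\Big\|\sum_{k<n}\xi^k\Big\|_{H^{s_0}}\leq2\ve\lambda_1^{1/8}.
\end{equation}
Consequently $M=(\sum_{j\leq J_{n-1}}S_j)D+E$, where $E=-\ve^{-1}\sum_{k<n}\n\xi^k(t,0)$ is
$O(\lambda_1^{1/8})$. For $Q$ large, $|E|\leq\eta$, and point 1 follows from proposition
\ref{cascade}(a) for the previous generations. Let $v=v^n$ and $\om=\curl v$. Reversing time in
\eqref{model}, we get
\begin{equation}\label{eqv}
\p_tv+\om b+\n\varpi=0,\qquad b=\n\bar u(t,0)x+v,\qquad\varpi=-\Delta^{-1}\dv(\om b).
\end{equation}

\paragraph{Bounds on the previous solution}
By \eqref{Hn}, $\|(\bar l,\bar u)\|_{X^m}\prec\ve$, and the equations give
$\|\p_t(\bar l,\bar u)\|_{X^{m-2}}\prec\ve$. We introduce the function
$$\chi(t,x)=\frac{\bar\rho(t,0)}{\bar\rho(t,x)},$$
which is even and equal to $1$ at the origin. The field $\bar u$ is odd, and $\curl\bar u$ is even
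and vanishes at the origin. Taylor's formula therefore gives
\begin{equation}\label{parent}
\begin{aligned}
&|\n\bar u|+|\p_t\n\bar u|+|\n^2\chi|\prec\ve,
&&|\bar u|+|\p_t\bar u|+|\n\chi|\prec\ve\min(1,|x|),\\
&|\bar u-\n\bar u(t,0)x|\prec\ve|x|^3,\quad
&&|\curl\bar u|+|\chi-1|+|\p_t\chi|\prec\ve\min(1,|x|^2).
\end{aligned}
\end{equation}

\paragraph{Bounds on the new rings}
Since $A_j\leq j$, we have $C_1z_j\leq\lambda$, so $\om$ is supported in $\{|x|\leq\lambda\}$.
Proposition \ref{cascade}(c) gives $|\n^i\om|\prec\ve\lambda^{-i}$, for $i$ in any fixed finite
range. The moments of order $0$ and $1$ of $\om$ vanish, and \eqref{decay} yields
\begin{equation}\label{v}
|\n^i\Delta^{-1}\om|\prec\ve\lambda^{2-i}\jx^{-d-i},\qquad
|\n^iv|\prec\ve\lambda^{1-i}\jx^{-d-1-i}.
\end{equation}
On the support of $\om$ we thus have $|\n^ib|\prec\ve\lambda^{1-i}$. The transport equation gives
$|\n^i\p_t\om|\prec\ve^2\lambda^{-i}$, whence
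\begin{equation}\label{dtv}
|\p_tv|\prec\ve^2\lambda\jx^{-d-1}.
\end{equation}
The field $\om b$ is odd, so it has mean zero. It satisfies $|\n^i(\om b)|\prec\ve^2\lambda^{1-i}$
and, by \eqref{parent} and \eqref{dtv}, $|\p_t(\om b)|\prec\ve^2\lambda$. Using \eqref{decay} again,
\begin{equation}\label{varpi}
|\varpi|+|\p_t\varpi|+|x||\n\varpi|\prec\ve^2\lambda^2\jx^{-d}.
\end{equation}

\subsection{The approximate solution}
We keep the density $\bar\rho$ and we set
$$\tv=\chi v,\qquad\tu=\bar u+\tv.$$
The purpose of the factor $\chi$ is that $\dv(\bar\rho\tv)=0$, so the first equation of
\eqref{approx} holds exactly. From \eqref{lamb} and \eqref{eqv}, the second one holds with
\begin{align*}
p&=\varpi-\bar u\cdot\tv-\tfrac12|\tv|^2,\\
F&=\p_t\big((\chi-1)v\big)+(\curl\bar u)\tv+\curl\big((\chi-1)v\big)\tu+\om(\tu-b).
\end{align*}
The estimates \eqref{parent} and \eqref{v} give $|\tu|\prec\ve|x|$ and
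\begin{equation}\label{corr}
\begin{gathered}
|(\chi-1)v|\prec\ve^2\lambda^3\jx^{1-d},\qquad|\n((\chi-1)v)|\prec\ve^2\lambda^2\jx^{-d},\\
|\n\dv\tv|=|\n(v\cdot\n\chi)|\prec\ve^2\lambda\jx^{-d-1}.
\end{gathered}
\end{equation}
On the support of $\om$ we also have
$\tu-b=\bar u-\n\bar u(t,0)x+(\chi-1)v\prec\ve\lambda^3$. Together with \eqref{dtv} and
\eqref{varpi}, this yields
$$|F|\prec\ve^2\lambda^3\jx^{1-d},\qquad|p|+|\p_tp|+|x||\n p|\prec\ve^2\lambda^2\jx^{-d}.$$
As $d\geq3$, $\langle x\rangle^{1-d}$ belongs to $L^2$ and $\langle x\rangle^{-d}$ to $L^{2_*}$.
Hence, uniformly on $[0,T]$,
\begin{equation}\label{residual}
\|(\chi-1)v\|_2+\|F\|_2+\|p\|_{2_*}+\|\p_tp\|_{2_*}+\big\||x|\n p\big\|_{2_*}
\prec\ve^2\lambda^{d/2+3}.
\end{equation}
This should be compared with $\|v\|_2\prec\ve\lambda^{d/2+1}$: the gain is the Mach number
$\ve\lambda^2$.

\subsection{The exact solution}
Let $(l,u)$ be the maximal solution whose data are given by point 2. It is symmetric and $H^\infty$.
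Set $\xi=u-\bar u-v$. At time $0$ we have $l=\bar l=0$, $\chi=1$ and
$\xi(0)=\dv((\vartheta-1)\Delta^{-1}\om(0))$. By \eqref{v},
\begin{equation}\label{init}
\|\xi(0)\|_{H^m}\prec\ve\lambda^{d+2}\leq\ve\lambda^{d/2+3}.
\end{equation}
We argue by continuity, assuming that on an interval $[0,T']\subset[0,T]$
\begin{equation}\label{boot2}
\|(l-\bar l,\xi)\|_{X^{s_0}}\leq\ve\lambda^{1/8}.
\end{equation}
For $Q$ large, \eqref{old} and \eqref{boot2} imply that $l$ and $\bar l$ satisfy \eqref{delta0}. Let
$\mathcal{M}$ be as in proposition \ref{stability}. From \eqref{old}, \eqref{corr}, \eqref{boot2}
and Sobolev's embedding,
$$\mathcal{N}(l,u)\leq\mathcal{M}\leq C\ve+C\sum_{k\leq n}\|\n v^k\|_\infty.$$
By proposition \ref{cascade}(a), each ring contributes at most $1$ to the time integral of the last
sum. Since $\ve T=1$, we get
\begin{equation}\label{gronwall}
\int_0^{T'}\mathcal{M}\,dt\leq CJ_n,\qquad\text{hence}\qquad
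\exp\Big(C\int_0^{T'}\mathcal{M}\,dt\Big)\prec1.
\end{equation}

\paragraph{The high norm}
By \eqref{v}, $\|v(t)\|_{H^m}\prec\ve\lambda^{d/2+1-m}$. The same bound holds for $\bar u$ and, by
\eqref{init}, for $u(0)$. Proposition \ref{tame} and \eqref{gronwall} give on $[0,T']$
\begin{equation}\label{high}
\|(l,u)\|_{X^m}+\|(l-\bar l,\xi)\|_{X^m}\prec\ve\lambda^{d/2+1-m}.
\end{equation}

\paragraph{The low norm}
As $u$ is odd, $|u|\leq|x|\,\|\n u\|_\infty$. From \eqref{residual} and \eqref{gronwall},
$$\int_0^{T'}\big(\|F\|_2+\|D_tp\|_{2_*}\big)dt\prec\ve\lambda^{d/2+3}.$$
We apply proposition \ref{stability}. Since $\xi=u-\tu+(\chi-1)v$, the bounds \eqref{residual},
\eqref{init} and \eqref{gronwall} imply on $[0,T']$
\begin{equation}\label{low}
\|(l-\bar l,\xi)\|_{X^0}\prec\ve\lambda^{d/2+3}.
\end{equation}

\paragraph{End of the proof of proposition \ref{induction}}
We interpolate between \eqref{low} and \eqref{high}. As $s_0=m/8=(d+5)/2$,
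$$\frac78\Big(\frac d2+3\Big)+\frac18\Big(\frac d2+1-m\Big)=\frac14,\qquad\text{so that}\qquad
\|(l-\bar l,\xi)\|_{X^{s_0}}\prec\ve\lambda^{1/4}.$$
If $Q$ is large, independently of $n$ and $\ve$, this is smaller than $\ve\lambda^{1/8}/2$, which
improves \eqref{boot2}. By \eqref{init}, the improved bound holds at $t=0$. As long as \eqref{boot2}
holds, $\rho$ stays in a compact subset of $I$ and $\mathcal{N}(l,u)$ is bounded, so the blow-up
criterion allows us to continue the solution. Thus $(l^n,u^n):=(l,u)$ exists on $[0,T]$ and
satisfies the first bound of \eqref{Hn}. The second one follows from \eqref{high} for $Q$ large.
\qed

\section{Passage to the limit, end of proof}\label{seclimit}
We now have a ring $V_j$ for every $j\geq1$, which satisfies (a), (b), (c) of proposition
\ref{cascade}. Since $\ell_{j+1}\leq\ell_j/L$ for all $j$, the inequality \eqref{nested} also holds
between two generations. The rings have therefore disjoint supports, and $z_j\leq(4C_1^2)^{-j}$. If
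the ring $j$ belongs to the generation $n$, then $j\geq Q^{n-1}$, so
\begin{equation}\label{scales}
L^{-(1+Q^2)j}\leq\ell_j\leq L^{-j}.
\end{equation}
From here on the constants may depend on $Q$ unless otherwise stated, but never on $\ve$.

\subsection{Convergence of the rings}
Let $V=\sum_{j\geq1}V_j$. We recall that $N_j\leq2^j$ and $L\geq64$. By \eqref{decay} and (b),
$\|V_j\|_\infty\lesssim z_jN_j$. As $\om_j$ is supported in the unit ball, (c) gives
$$\|V_j\|_{H^2}\lesssim\|\om_j\|_{\dot H^1}\lesssim N_j\ell_j^{1/2}.$$
Hence the series converges in $C([0,1],H^2\cap L^\infty)$.

Now let $\tau\in[\tau_0,1]$ with $\tau_0>0$, so that $\mu_j\leq\tau_0^{-2}N_j^{-1}$. We interpolate
between the bound on $\n V_j$ in (a) and the bound on $\n^2V_j$ in (c). With \eqref{scales} and
$A_j\leq j$, this gives
$$\|\n V_j\|_{C^{0,\alpha}}\lesssim\mu_j+\mu_j^{1-\alpha}\big(N_j\ell_j^{-1}e^{2j}\big)^\alpha
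\lesssim\tau_0^{-2}N_j^{-1}\big(4e^2L^{1+Q^2}\big)^{\alpha j}.$$
If $d\geq5$ we have $(d-4)/2\geq1/2$, and (c) together with lemma \ref{ode} gives
$$\|\om_j\|_{\dot H^{d/2+\alpha}}\lesssim\eta N_je^{-\frac{d-4}{2}A_j}\big(e^{A_j}/\ell_j\big)^\alpha
\lesssim\tau_0^{-2}N_j^{-1}\big(eL^{1+Q^2}\big)^{\alpha j}.$$
We fix $\alpha\in(0,1)$ such that $(4e^2L^{1+Q^2})^\alpha<1+\eta$. Then the series $V$ converges in
$C([\tau_0,1],C^{1,\alpha})$, and also in $C([\tau_0,1],H^{d/2+1+\alpha})$ if $d\geq5$. All these
bounds are independent of $\ve$.

\subsection{Existence and uniqueness}
By \eqref{Hn}, $l^n\to l$ in $C([0,T],H^{s_0+1})$ and $\sum_{k\leq n}\xi^k\to\xi$ in
$C([0,T],H^{s_0})$, with
\begin{equation}\label{final}
\|(l,\xi)\|_{X^{s_0}}\leq2\ve\lambda_1^{1/8}.
\end{equation}
Therefore $u^n$ converges to
$$u(t)=-\ve V(1-\ve t)+\xi(t)$$
in $C([0,T'],H^2\cap C^{1,\alpha})$ for every $T'<T$. The convergence of $l^n$ holds in $C^3_b$, so
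we can pass to the limit uniformly in each term of \eqref{EKl}. Since $\QQ u=\QQ\xi$, the limit is a
regular solution on $[0,T)$. The bound \eqref{small} follows from \eqref{final} and the previous
subsection.

At $t=0$ we have $\rho=\rho_c$ and
$$u_0=-\ve\dv\Big(\vartheta\,\Delta^{-1}\sum_j\om_j(1)\Big).$$
This field is supported in the unit ball. It is divergence free because the matrices $\om_j$ are
antisymmetric. It is smooth outside the origin because the sum is locally finite there. Taking
$\tau_0=1$ above, we find $\|u_0\|_{C^{1,\alpha}}+\|u_0\|_{H^2}\leq C\ve$.

For $Q$ large, \eqref{final} implies $\|l\|_{W^{1,\infty}}\leq\delta_0/2$. Consider another regular
solution with the same data. By proposition \ref{stability} with $F=0$ and $p=0$, it coincides with
$(l,u)$ as long as it satisfies \eqref{delta0}. By continuity, it coincides with $(l,u)$ on their
whole common interval of definition.

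\subsection{Blow-up}
The function $N\mapsto(1+N\tau)^{-2}$ is decreasing, so (a) gives
$$\|\n V(\tau)\|_\infty\lesssim\sum_j\mu_j(\tau)\lesssim\int_0^\infty\frac{dN}{(1+N\tau)^2}
=\frac1\tau.$$
Conversely, given $\tau\in(0,1]$, let $j$ be the largest index such that $N_j\tau\leq1$. Then
$N_j\geq1/(2\tau)$, and $A_j(\tau)\leq2G_1$ by lemma \ref{ode}. Since the rings have disjoint
supports, (b) implies
$$\|\curl V(\tau)\|_\infty\geq\|\om_j(\tau)\|_\infty\geq\frac{c_1}{\tau},$$
where $c_1>0$ depends only on $d$. On the other hand, by \eqref{final},
$\|\curl\xi\|_\infty\leq C_2\ve\lambda_1^{1/8}$ with $C_2$ independent of $Q$. We may assume that
$Q$ was chosen so large that $C_2\lambda_1^{1/8}\leq c_1/2$. As $\ve/\tau=1/(T-t)$ and
$\ve\leq1/(T-t)$, we obtain \eqref{rate}. This proves theorem \ref{theo3}.

Finally let $d\geq5$ and $s=d/2+1+\alpha$, so that $s\leq s_0$. The convergence of $V$ in $H^s$ and
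\eqref{final} show that $\|u_0\|_{H^s}\leq C\ve$ and
$(\rho-\rho_c,u)\in C([0,T),H^{s+1}\times H^s)$. Thus $(\rho,u)$ is the solution of theorem
\ref{LWP}. By \eqref{rate} its $H^s$ norm is unbounded as $t\to T$, hence $T^*=1/\ve$. This proves
theorem \ref{theo5}. \qed

\appendix
\section{The potential estimates}
\begin{lemma}
Let $d\geq3$, and let $f$ be smooth and supported in $\{|x|\leq R\}$.
\begin{enumerate}
\item If $\|f\|_\infty\leq W$ and $R\|\n f\|_\infty\leq\Lambda W$ with $\Lambda\geq1$, then
\begin{equation}\label{log}
\|\n^2\Delta^{-1}f\|_\infty\leq CW(1+\log\Lambda).
\end{equation}
\item Let $i,q\geq0$. If the moments of $f$ of order less than $q$ vanish, and
$R^k\|\n^kf\|_\infty\leq W$ for $0\leq k\leq\max(i-1,0)$, then
\begin{equation}\label{decay}
|\n^i\Delta^{-1}f(x)|\leq C_{i,q}\,WR^{2-i}\langle x/R\rangle^{2-d-q-i}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
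By scaling we may assume $R=1$. Let $\Gamma$ be the fundamental solution of the Laplacian, so that
$|\n^i\Gamma(x)|\lesssim|x|^{2-d-i}$.

For the first point, $\n^2\Delta^{-1}f$ is the sum of a multiple of $f$ and of the principal value of
$\n^2\Gamma*f$, and $\n^2\Gamma$ has mean zero on spheres. The region $|x-y|\leq1/\Lambda$
contributes at most $C\|\n f\|_\infty/\Lambda\leq CW$. The region $1/\Lambda\leq|x-y|\leq1$
contributes at most $CW\log\Lambda$, and the rest at most $CW$.

For the second point, if $|x|\leq2$ we put at most one derivative on $\Gamma$ and the others on $f$.
If $|x|\geq2$ we put all the derivatives on $\Gamma$, and we subtract from $\n^i\Gamma(x-y)$ its
Taylor polynomial of degree $q-1$ at $y=0$.
\end{proof}

\end{document}
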